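\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Disp}{\mathcal D}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Metric $k$-Median Below $1+2/e$ When Every Point Is a Candidate Center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The approximation threshold of metric $k$-median is now known to be $1+2/e$ when the candidate centers are listed separately from the clients. The matching hardness does not apply to the classical version, in which every input point may serve as a center. Anand and Lee~\cite{AL24} separated the two versions for parameterized algorithms, but no polynomial-time separation was known.

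We give a randomized polynomial-time $(1+2/e-10^{-10})$-approximation for the classical version. The gain is tiny, but it shows that this version is strictly easier than the general one unless $\mathrm{NP}\subseteq\mathrm{BPP}$. It also takes uniform-cost facility location on a finite metric space below the Guha--Khuller constant $1.463\ldots$

We use the dispersion dichotomy of Byrka, Guo, Hu, Li, Shin, Vajanopath, Wan, and Wang~\cite{BGH26b}. First, we show that the rounding process behind the factor $1+2/e$ saves an amount proportional to the dispersion of a client's fractional distances. This rests on a strengthened comparison inequality, which we prove from scratch. Second, for clients of small dispersion, we obtain factor $1.73$ by occasionally opening a client in place of a fractional facility.
\end{abstract}

\section{Introduction}

An instance of $k$-median consists of clients $C$, candidate facilities $F$, a metric $d$ on $C\cup F$, and an integer $k\ge1$. We must choose a set $O\subseteq F$ of at most $k$ facilities minimizing
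\[
\cost(O)=\sum_{j\in C}d(j,O).
\]
We write $\OPT_k$ for the optimum. In the \emph{supplier version}, $F$ is arbitrary. In the \emph{classical version}, the input is just a finite metric space and $F=C$. Throughout, $\beta:=1+2/e\approx1.7358$.

\subsection{Previous results}

\paragraph{The supplier version.}
Constant factors were first obtained by LP rounding~\cite{CGTS02}, the primal-dual method~\cite{JV01}, and local search~\cite{AGK04}. Li and Svensson~\cite{LS16} went below $3$ by showing that a constant number of extra facilities can be removed almost for free. Factor $2+\varepsilon$ was reached by a greedy algorithm~\cite{CGLSS25} and then by iterative randomized rounding~\cite{BGH26a}. In 2026 it was lowered to $1.9999$~\cite{BGH26b} and to $1.95$~\cite{BCF26}. A manuscript of OpenAI~\cite{OAI26} achieves $\beta+\varepsilon$, matching the hardness of Jain, Mahdian, and Saberi~\cite{JMS02}.

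\paragraph{The classical version.}
In the hard instances of~\cite{JMS02}, an uncovered client is at distance $3$ from the open facilities, while any two clients are at distance $2$. If clients may be opened, the reduction gives only $1+1/e$. Anand and Lee~\cite{AL24} raised this to $1.416$ under the Unique Games Conjecture. They also gave a $1.546$-approximation in time $f(k)\,n^{O(1)}$. In polynomial time, the best ratio we know of is the $\beta+\varepsilon$ inherited from the supplier version.

\paragraph{Facility location.}
Let $\alpha_*\approx1.463$ solve $\alpha_*=1+2e^{-\alpha_*}$. Guha and Khuller~\cite{GK99} showed that uncapacitated facility location is hard to approximate below $\alpha_*$. Hajiaghayi, Mahdian, and Mirrokni~\cite{HMM26} attain $\alpha_*$ by building on~\cite{OAI26}. Their further improvement vanishes as the number of facilities grows.

\subsection{Our results}

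\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm for $k$-median with $F=C$ that opens at most $k$ facilities and has expected cost at most $(1+2/e-10^{-10})\,\OPT_k$.
\end{theorem}

Thus, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the two versions have different approximation thresholds. We have not optimized the constant, and we do not determine the threshold of the classical version. The theorem follows from a rounding result that holds client by client and needs only $C\subseteq F$.

\begin{theorem}\label{thm:rounding}
There are an absolute constant $c$ and a randomized polynomial-time algorithm with the following property. Given an instance with $C\subseteq F$ and a feasible solution of the standard LP, it opens at most $k+c$ facilities, and the expected distance of every client is at most $\beta-1.5\cdot10^{-10}$ times its fractional cost.
\end{theorem}

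\begin{corollary}\label{cor:ufl}
For facility location with $F=C$ and equal opening costs, a randomized polynomial-time algorithm finds an $(\alpha_*-10^{-11})$-approximate solution with high probability.
\end{corollary}

\subsection{Further related work}

Harris, Li, Pensyl, Srinivasan, and Trinh~\cite{HLPST19} study distributions over $k$-center solutions. For $F=C$, they bound every client's expected distance by $1.592$ times the optimal radius. They sometimes open the client at the center of a cluster instead of a fractional facility, an idea also used in~\cite{AL24}. We borrow it. Their bound assumes one common radius, whereas here each client has its own distribution of distances.

\subsection{Overview of the techniques}

\paragraph{The plan.}
We follow the scheme of~\cite{BGH26b}. We make the LP solution $\delta$-integral for a constant $\delta$ and round it in two ways. For a client $j$, let $V_j$ be its fractional cost, and let $M_j$ be the mean amount by which its fractional distances exceed $V_j$. Up to arbitrarily small losses, the two roundings give
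\[
\E[d(j,O_A)]\le\beta V_j-\frac{M_j}{20000},
\qquad
\E[d(j,O_B)]\le1.73\,V_j+1730\,M_j .
\]
A suitable mixture cancels $M_j$ and leaves a factor below $\beta$.

\paragraph{Algorithm A: the factor $\beta$ is tight only without dispersion.}
This rounding repeatedly opens a random fractional facility and closes nearby ones, with probabilities that taper off with distance. The taper and the main term of the potential are due to~\cite{OAI26}, and we use them in the sequential form of~\cite{HMM26}. In those papers, the drift of the potential is controlled by a finite comparison inequality. We prove a version with an extra negative term proportional to the dispersion. As in~\cite{BGH26b}, dispersion decays at a bounded rate, so this term pays for a credit in the potential. The number of facilities is controlled by the splitting and biasing method of~\cite{BGH26b}.

\paragraph{Algorithm B: opening clients.}
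Suppose all fractional facilities of $j$ are at distance $1$. Under standard bundle rounding, $j$ misses all of them with probability up to $1/e$, and then pays $3$ to reach the bundle of its representative. Opening the representative itself lowers this $3$ to $2$. However, it takes opening probability from the members of the bundle. This hurts clients of much smaller radius, for whom the representative is too far away to help.

We therefore open only \emph{isolated} representatives, whose surroundings contain little more than one unit of opening. A much smaller client that touches such a bundle has most of its mass inside it, and gains from negative correlation. A client that is not isolated gains from the surplus around it. Finally, isolated clients get slight priority in the filtering. Each of them then has either an isolated representative or a noticeably smaller one.

\paragraph{From $k+O(1)$ facilities to $k$.}
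The reduction of~\cite{LS16} deletes candidate facilities, which would destroy the property $C\subseteq F$. We use the approximation scheme of Awasthi, Blum, and Sheffet~\cite{ABS10} for stable instances instead.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} lists the results we import. Section~\ref{sec:comparison} proves the comparison inequality. Sections~\ref{sec:A} and~\ref{sec:B} analyze the two roundings, and Section~\ref{sec:final} combines them.

\section{Preliminaries}\label{sec:prelim}

\paragraph{LP relaxation.}
The standard LP minimizes $\sum_{i,j}d(i,j)x_{ij}$ subject to $\sum_ix_{ij}=1$, $0\le x_{ij}\le y_i\le1$, and $\sum_iy_i\le k$. Let $\cost_{\mathbf y}(j)$ be the cost of assigning $j$ to its nearest unit of $\mathbf y$. The next theorem is the case $p=1$ of~\cite[Theorem~3.1]{BGH26b}, repeated until its facility bound holds.

\begin{theorem}[\cite{BGH26b}]\label{thm:pre}
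Let $\varepsilon>0$ be a sufficiently small constant with $1/(2\varepsilon)\in\mathbb N$, and let $\delta=\varepsilon^{16}$. From a feasible $\mathbf y$ one can sample, in expected polynomial time, a vector $\mathbf y'$ of multiples of $\delta$ with total in $[1,k+3]$ such that $\E[\cost_{\mathbf y'}(j)]\le(1+O(\varepsilon))\cost_{\mathbf y}(j)$ for every $j$.
\end{theorem}

Given $\mathbf y'$, replace each facility $i$ by $y'_i/\delta$ colocated \emph{copies}. A set $S$ of copies has mass $y(S)=\delta|S|$, and $Y_0\in[1,k+3]$ is the total mass. Let $F_j$ consist of the $1/\delta$ copies nearest to $j$. For a fixed client $j$, write $d_i=d(i,j)$ and
\[
V(S)=\delta\sum_{i\in S}d_i,\qquad
\Disp(S)=\delta^2\sum_{i,t\in S}|d_i-d_t|,\qquad
V_j=V(F_j),\qquad
M_j=\delta\sum_{i\in F_j}(d_i-V_j)_+ .
\]
By Jensen's inequality, $\Disp(F_j)\ge\delta\sum_{i\in F_j}|d_i-V_j|=2M_j$.

\paragraph{Dependent rounding.}
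\begin{lemma}[\cite{Sri01}; see {\cite[Section~2]{BGH26b}}]\label{lem:dep}
Let items $K$ have values $z_K\in[0,1]$, and fix disjoint pairs of items, each of total value at least $1$. One can sample $X_K\in\{0,1\}$ in polynomial time such that $\E X_K=z_K$, $\sum_KX_K\le\lceil\sum_Kz_K\rceil$, every pair contains an item with $X_K=1$, and $\E\prod_{K\in\mathcal S}(1-X_K)\le\prod_{K\in\mathcal S}(1-z_K)$ for every set $\mathcal S$.
\end{lemma}

\paragraph{Stable instances.}
\begin{theorem}[\cite{ABS10}]\label{thm:abs}
For all constants $\alpha,\varepsilon>0$, there is a polynomial-time $(1+\varepsilon)$-approximation for the instances of $k$-median with $F=C$ that satisfy $\OPT_{k-1}>(1+\alpha)\OPT_k$.
\end{theorem}

\section{A Comparison Inequality with a Dispersion Term}\label{sec:comparison}

This section is purely analytic. Section~\ref{sec:A} uses only Lemma~\ref{lem:scalar} and Theorem~\ref{thm:comparison}.

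\subsection{Coefficients and Statement}

For $v\in[0,1]$, define
\[
A(v)=3-2\int_0^1e^{-vt}\,dt,\qquad
P=\tfrac12A'(v)=\int_0^1te^{-vt}\,dt,\qquad
\mu=A(v)-1-vA'(v).
\]
The function $A$ is concave, with $A(0)=1$ and $A(1)=\beta$, and $P$ decreases from $1/2$ to $1-2/e$. The tangent to $A$ at $v$ is
\[
a_v(y)=1+\mu+2Py .
\]
We also put $T=\mu+2P$, $\bar a=1+T=a_v(1)$, $\bar u=2P(1-v)$, $\Delta_P=P-(1-2/e)$, and $\Delta_T=T-2/e$.

\begin{lemma}\label{lem:scalar}
For $v\in(0,1]$, the following hold.
\begin{enumerate}
\item[(a)] $v^2/500\le\mu\le v(1-2P)$ and $2/e\le T\le1$.
\item[(b)] $\Delta_P\le0.304\,\bar u$ and $\Delta_P+\Delta_T\le\bar u/2$.
\item[(c)] $4.403\Delta_P+0.664\Delta_T\le1.25\,\bar u+0.0123$.
\item[(d)] If $v=e^{-\tau}$, then $1+3y-(1+y)a_v(y)-2Py+\partial_\tau a_v(y)=-2P(y-v)^2$ for all $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=1-v$ and $J_n=\int_0^1t^ne^{-t}\,dt$. This sequence is decreasing, with $J_1=1-2/e$, $J_2=2-5/e$, and $J_3=6-16/e$. We have $P=\sum_{n\ge0}J_{n+1}w^n/n!$ and $dT/dw=2w\,dP/dw$. Hence, for $n\ge1$, the coefficient of $w^n$ in $\bar u$ is $c_n=2J_n/(n-1)!$. The corresponding coefficients in $\Delta_P$ and $\Delta_T$ are
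\[
\frac{J_{n+1}}{2nJ_n}\,c_n\qquad\text{and}\qquad\frac{n-1}{n}\,c_n .
\]

(a) We have $\mu(0)=0$ and $\mu'=-vA''\ge2J_2v$, so $\mu\ge J_2v^2$. Concavity gives $A(v)\le1+v$, which is the upper bound on $\mu$. The function $T$ increases with $w$ from $2/e$ to $1$.

(b) The first claim holds coefficientwise, since $J_2/(2J_1)<0.304$. The function $\Delta_P+\Delta_T-\bar u/2$ has nonnegative coefficients for $n\ge2$, so it is convex in $w$. It vanishes at $w=0$ and $w=1$.

(c) In $4.403\Delta_P+0.664\Delta_T-1.25\bar u$, the coefficient of $w$ is below $0.04654$ and that of $w^2$ is below $-0.04405$. For $n\ge3$, the coefficient is at most $(0.664+1.5375/n-1.25)c_n<0$. The function is therefore at most $0.04654^2/(4\cdot0.04405)<0.0123$.

(d) From $vA=3v-2+2e^{-v}$ we get $(1+v)A+vA'=1+3v$. Differentiating gives $A+(2+v)A'+vA''=3$. Now substitute $a_v(y)=A+A'(y-v)$ and $\partial_\tau a_v(y)=-vA''(y-v)$, and expand in powers of $y-v$. The two identities cancel the constant and linear terms.
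\end{proof}

Fix $v,y\in(0,1]$ and a finite index set, and let $\E_i,\E_t$ denote uniform averages over it. Consider numbers $D_i\ge0$ with $\E_iD_i=1$, numbers $R_i\ge0$, and numbers $s_i,q_{ti}\in[0,1]$. We call them \emph{admissible} if
\begin{equation}\label{eq:adm}
R_i(1-Pq_{ti})\le D_i+D_t\qquad\text{whenever }q_{ti}<1 .
\end{equation}
Define
\begin{gather*}
Z_i=D_i+1,\qquad\rho_i=\E_tq_{ti},\qquad X_i=(1-\rho_i)R_i,\qquad I_i=\E_t(1-q_{ti})(D_t-\bar aD_i)_+,\\
\Lambda_i=(1-Ps_i)(X_i-Z_i)+\rho_i\bigl(\mu D_i+(2-s_i)PyZ_i\bigr)-I_i .
\end{gather*}
We call $\Lambda_i$ the value of \emph{row} $i$. Finally, let $m=\E_t(1-D_t)_+$.

\begin{theorem}\label{thm:comparison}
For all admissible data,
\[
\E_i\Lambda_i\le\frac{2P(y-v)^2}{y}-\frac{v^2m}{2000}.
\]
\end{theorem}

The average $\E_i\Lambda_i$ is the comparison expression of~\cite{OAI26,HMM26}, with $a_v(y)$ replaced by its upper bound $\bar a$. The idea of paying for positive rows with rows of smaller $D_i$ also comes from~\cite{OAI26}. The term in $m$ is what we need in addition.

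Each $\Lambda_i$ is nondecreasing in $y$, so we may assume $y\ge v$. For the rest of the section, put
\[
\ell=2Py,\qquad u=2P(y-v)\in[0,\bar u],\qquad\gamma=v^2/500,\qquad\kappa=\max\{\mu+\ell,\,1-P\}\le1 .
\]
Then $\ell=2P-(\bar u-u)$, and the first term in the theorem equals $u^2/\ell$.

\subsection{Bounds for a Single Row}

For $\varphi\in[1-P,1]$, let $\omega(\varphi)=(\sqrt\varphi-\sqrt{1-P})^2/P$. For $q\in[0,1]$ and $z=1-Pq$, the AM--GM inequality gives
\begin{equation}\label{eq:line}
\frac{1-q}{1-Pq}-1+\varphi q=\frac{\varphi+1-P-\varphi z-(1-P)/z}{P}\le\omega(\varphi).
\end{equation}
Write $\omega=\omega(\kappa)$ and $\omega_1=\omega(1)$. Since $\omega'(\varphi)\le1$, we have $\omega_1-\omega\le1-\kappa$. Also put
\[
x_0=\frac{1-\omega_1}{\bar a+\omega_1}<\frac1{\bar a},\qquad\nu=\Pr_t[D_t>1].
\]
In the next two lemmas we fix a row and drop the index $i$.

\begin{lemma}\label{lem:row}
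Let $L=l'D+l$ with $l,l'\in[0,\kappa]$, and let $Y(L)=X-Z+\rho L-I$. Then
\begin{enumerate}
\item[(i)] $Y(L)\le\omega Z+\E_t(L-D-D_t)_+$;
\item[(ii)] $Y(L)\le\omega Z+\nu(\bar aD-1)_+$;
\item[(iii)] $Y(L)\le\omega Z-(1-\omega_1-l)_+(1-D/x_0)$ if $D\le x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_t=D+D_t$, so that $\E_tx_t=Z$. Note that $L\le\kappa Z$. We have $Y(L)=\E_tf_t$, where
\[
f_t=(1-q_t)R+q_tL-x_t-(1-q_t)(D_t-\bar aD)_+ .
\]

(i) If $x_t<(1-P)R$, then~\eqref{eq:adm} forces $q_t=1$, and so $f_t=L-x_t$. Every other index satisfies $x_t\ge R(1-Pq_t)$. If there are such indices, let $\rho'$ and $Z'$ be the averages of $q_t$ and $x_t$ over them. Then $R\le Z'/(1-P\rho')$. Also $Z'\ge Z$, because these indices have the largest values of $x_t$; hence $L\le\kappa Z'$. By~\eqref{eq:line}, the average of $f_t$ over them is at most
\[
(1-\rho')R+\rho'L-Z'\le\omega Z' .
\]
Their contribution to $\E_tf_t$ is therefore at most $\omega\E_tx_t=\omega Z$.

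(ii) By~\eqref{eq:adm} and~\eqref{eq:line}, for every $t$ and $\varphi$,
\begin{equation}\label{eq:point}
(1-q_t)R-x_t\le(\omega(\varphi)-\varphi q_t)\,x_t .
\end{equation}
Take $\varphi=\kappa$. Since $L-\kappa x_t\le\kappa(1-D_t)$, we get
\[
f_t\le\omega x_t+\kappa\bigl[q_t(1-D_t)-(1-q_t)(D_t-\bar aD)_+\bigr].
\]
The bracket is at most $1-D_t$ when $D_t\le1$, and at most $1-D_t+(\bar aD-1)_+$ when $D_t>1$. Now average, using $\E_tD_t=1$ and $\kappa\le1$.

(iii) If $1-\omega_1-l<0$, the claim follows from (ii). Otherwise take $\varphi=1$ in~\eqref{eq:point} and drop the positive part in $f_t$. This gives $f_t\le(\omega_1-1)x_t+q_tL+(1-q_t)(1+\bar a)D$. Hence
\[
Y(L)\le\omega Z-\min\bigl\{(1-\omega_1+\omega)Z-L,\ \ 1-\bar aD-(\omega_1-\omega)Z\bigr\}.
\]
The first entry is at least $1-\omega_1-l$, because $1-\omega_1+\omega\ge\kappa\ge l'$. The second is at least $(1-\omega_1)(1-D/x_0)$.
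\end{proof}

Next we remove the parameter $s$ and set aside the saving. Define
\[
N=(1-\rho)(Z-R)_+,\qquad
\theta=\ell+\gamma-\frac{1-T}{\bar a},\qquad
g=(1-\omega_1-P-Py-2\gamma)_+ ,
\]
and let $W=\Lambda+\frac\gamma2(\rho+N)-\omega Z$.

\begin{lemma}\label{lem:W}
Every row satisfies $\rho+N\ge m/(1+Z/2)$. Moreover,
\begin{enumerate}
\item[(i)] $W\le\E_t(\theta-D_t)_+$ if $D\ge1/\bar a$;
\item[(ii)] $W\le\nu(\bar aD-1)_+$;
\item[(iii)] $W\le-g(1-D/x_0)$ if $D\le x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $q_t<1$, then~\eqref{eq:adm} gives
\[
1-D_t\le(Z-R)(1-Pq_t)+Pq_tZ\le(Z-R)_++q_tZ/2 .
\]
So $(1-D_t)_+\le q_t+(1-q_t)(Z-R)_++q_tZ/2$ for every $t$. Averaging gives $m\le\rho+N+\rho Z/2$, which implies the first claim.

Since $\Lambda$ is affine in $s$, it suffices to prove (i)--(iii) for $s\in\{0,1\}$. Put
\[
L_0=(\mu+\ell)D+\ell+\gamma,\qquad L_1=\frac{(\mu+Py)D+Py}{1-P}+\gamma .
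\]
The coefficients of $L_0$ are at most $\kappa$, because $\gamma\le\mu$. Those of $L_1$ are at most those of $L_0$, because $P\le1/2$ and $\mu\le y(1-2P)$. Using $1-P\ge1/2$ and $I\ge0$, we get
\[
\Lambda+\tfrac\gamma2(\rho+N)\le(1-Ps)\bigl(Y(L_s)+\gamma N\bigr)\qquad(s\in\{0,1\}).
\]
If $N>0$, then $Y(L_s)\le-(1-\rho)(Z-R)-\rho(Z-L_s)\le-N$, so $Y(L_s)+\gamma N\le(1-\gamma)Y(L_s)$. Consequently, a bound $Y(L_s)\le\omega Z+B$ implies $W\le B$ if $B\ge0$, and $W\le(1-Ps)(1-\gamma)B$ if $B<0$.

Now apply Lemma~\ref{lem:row}. Part (ii) is immediate. For (i), use $L_s-D\le\ell+\gamma-(1-T)D\le\theta$. For (iii), the resulting coefficients of $1-D/x_0$ are at least
\[
(1-\omega_1-2Py-2\gamma)_+\qquad\text{and}\qquad\bigl((1-P)(1-\omega_1)-Py-2\gamma\bigr)_+
\]
for $s=0$ and $s=1$, respectively. Both are at least $g$.
\end{proof}

\subsection{Summing the Rows}

\begin{lemma}\label{lem:sum}
Let $\chi=\max\{0,\ \theta-x_0,\ \bar a\theta-1\}$. For some $p\in[0,1]$,
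\[
\E_iW_i\le\max\bigl\{\chi/4,\ \ p\,\bigl((1-p)\theta_+-g\bigr)\bigr\}.
\]
\end{lemma}

\begin{proof}
Let $D_0=\max\{1/\bar a,\theta\}$. Since $\theta\le\ell+\gamma\le T$, we have $D_0\le1$. Let $p=\Pr_i[D_i<D_0]$, so that $\nu\le1-p$. Put
\[
h(x)=(1-x/x_0)_+,\qquad B(x)=(\theta-x)_++(\bar ax-1)_+ .
\]
Apply Lemma~\ref{lem:W}(i) to the rows with $D_i\ge D_0$, and parts (ii) and (iii) to the other rows. The sum in (i) involves only indices with $D_t<D_0$. Thus
\[
\E_iW_i\le\E_t\Bigl[\mathbf 1_{D_t<D_0}\bigl((1-p)B(D_t)-g\,h(D_t)\bigr)\Bigr].
\]
The function $B$ is convex, with $B(0)=\theta_+$, $B(x_0)\le\chi$, and $B(D_0)\le\chi$. Hence $B\le\theta_+h+\chi(1-h)$ on $[0,D_0]$. With $p'=\E_th(D_t)\in[0,p]$, we obtain
\[
\E_iW_i\le(1-p)\bigl(\theta_+p'+\chi(p-p')\bigr)-gp' .
\]
This is affine in $p'$, and its values at $p'=0$ and $p'=p$ give the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
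By Lemma~\ref{lem:W} and Jensen's inequality, $\E_i(\rho_i+N_i)\ge m/2$. Since $\E_iZ_i=2$,
\[
\E_i\Lambda_i\le2\omega+\E_iW_i-\gamma m/4 .
\]
It suffices to show that $2\omega\le\frac38u^2/\ell$ and that both terms in Lemma~\ref{lem:sum} are at most $\frac58u^2/\ell$.

\emph{The term $\omega$.}
By Lemma~\ref{lem:scalar}(b), $\mu+\ell+P-1=\Delta_P+\Delta_T-(\bar u-u)\le u/2$. So $0\le\kappa-(1-P)\le u/2$. Since $\kappa\ge y\max\{2P,1-P\}$,
\[
\bigl(\sqrt\kappa+\sqrt{1-P}\bigr)^2\ge y\Bigl(\sqrt{\max\{2P,1-P\}}+\sqrt{1-P}\Bigr)^2\ge\frac{8y}3 .
\]
For the last step, the square equals $4(1-P)$ if $P\le1/3$, and $1+P+2\sqrt{2P(1-P)}$ if $1/3\le P\le1/2$. Therefore $2\omega\le2(u/2)^2/(8Py/3)=\frac38u^2/\ell$.

\emph{Two linear estimates.}
As a function of $P$, $\omega_1=(2-P-2\sqrt{1-P})/P$ has a power series with positive coefficients, so it is convex. Its chord over $[1-2/e,1/2]$, and the tangent to $2/(1+T)$ at $T=2/e$, give
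\begin{equation}\label{eq:lin}
\omega_1\le0.07657+0.403\Delta_P<0.172,\qquad\frac2{\bar a}\ge1.15223-0.664\Delta_T .
\end{equation}
Note also that $\theta=2P+1-2/\bar a+\gamma-(\bar u-u)$ and $\gamma\le0.002$.

\emph{The term $\chi/4$.}
By~\eqref{eq:lin} and Lemma~\ref{lem:scalar}(b),
\begin{align*}
\theta-1/\bar a&\le-0.197+2\Delta_P+\Delta_T-(\bar u-u)\le-0.197+0.804\,\bar u-(\bar u-u),\\
1/\bar a-x_0&\le\omega_1(1+\bar a)/\bar a^2\le0.91\,\omega_1\le0.07+0.112\,\bar u .
\end{align*}
Since $u\le\bar u$ and $\bar a\le2$, it follows that
\[
\chi\le\max\{0,\ 0.916u-0.127,\ 1.608u-0.394\}\le2.4u^2 .
\]
The last step holds because both quadratics have negative discriminant. As $\ell\le1$, we get $\chi/4\le0.6u^2/\ell$.

\emph{The remaining term.}
If $\ell<0.21$, then $\theta<0.212$ and $g\ge1-0.172-0.5-0.105-0.004=0.219$, so the term is nonpositive. Otherwise let $\theta^*=\theta+(\bar u-u)/4\ge\theta$. Then
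\[
\theta^*=\tfrac34\ell+\tfrac12P+1-2/\bar a+\gamma\ge\tfrac34\ell-0.021\ge0.65\,\ell .
\]
Using $Py=P-(\bar u-u)/2$, then~\eqref{eq:lin}, and then Lemma~\ref{lem:scalar}(c),
\begin{align*}
\theta^*-g&\le4P+\omega_1-2/\bar a+3\gamma-1.25(\bar u-u)\\
&\le-0.0186+4.403\Delta_P+0.664\Delta_T+0.006-1.25(\bar u-u)\le1.25u .
\end{align*}
Hence
\[
p\bigl((1-p)\theta_+-g\bigr)\le\frac{(\theta^*-g)_+^2}{4\theta^*}\le\frac{1.5625\,u^2}{2.6\,\ell}\le\frac58\cdot\frac{u^2}{\ell}.\qedhere
\]
\end{proof}

\section{A Client-Dependent Bound for Tapered Rounding}\label{sec:A}

This section does not use the assumption $C\subseteq F$.

\begin{theorem}\label{thm:A}
For constants $\delta$ and $\varepsilon\le1/10$, there is a randomized algorithm, running in expected polynomial time, that opens at most $Y_0+O_{\varepsilon,\delta}(1)$ facilities and satisfies, for every client $j$,
\[
\E[d(j,O)]\le(1+3\varepsilon)\Bigl((\beta+3\delta)V_j-\frac{M_j}{20000}\Bigr).
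\]
\end{theorem}

\subsection{Algorithm}

Set $\xi=\varepsilon\delta$, $H=1+\lceil4/\xi\rceil$, and $\lambda=\ln(1+\xi/2)/(H+1)$. Each copy is \emph{alive}, \emph{open}, or \emph{closed}, and initially all are alive. An alive copy owns one \emph{token}, and an open copy owns $1/\delta$ tokens. Each token has mass $\delta$ and sits at its owner's location. The tokens have total mass at least $1$: this holds initially, and the first operation opens a copy.

The process runs in continuous time $\tau\ge0$, and the coefficients of Section~\ref{sec:comparison} are evaluated at $v=e^{-\tau}$. Fix a positive step function $\widehat P(\tau)$, with finitely many rational values and breakpoints, such that $P-\delta\le\widehat P\le P$.

\paragraph{Closing probabilities.}
Let $i$ be alive. Suppose first that the tokens at its location have mass at least $1$. Then set $r_i=0$, set $q_{xi}=1$ for $1/\delta$ of these tokens $x$, including its own, and set $q_{xi}=0$ for all other tokens. Otherwise choose $r_i>0$ so that the numbers
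\[
q_{xi}=\min\Bigl\{1,\ \frac{(1-d(i,x)/r_i)_+}{\widehat P}\Bigr\}
\]
satisfy $\delta\sum_xq_{xi}=1$. Such an $r_i$ exists by continuity, and it is found by solving a piecewise linear equation in $1/r_i$. In both cases $\delta\sum_xq_{xi}=1$, the token of $i$ has $q_{xi}=1$, and
\begin{equation}\label{eq:taper}
q_{xi}>0\ \Rightarrow\ d(i,x)\le r_i(1-\widehat Pq_{xi}),\qquad
q_{xi}<1\ \Rightarrow\ d(i,x)\ge r_i(1-\widehat Pq_{xi}).
\end{equation}

\paragraph{Operations.}
For a token $x$, let $Q_x$ be the random set that contains each alive copy $i$, other than the owner of $x$, independently with probability $q_{xi}$. A set $Q$ is cut, by a fixed rule, into $\max\{1,\lceil y(Q)/H\rceil\}$ ordered \emph{fragments} whose sizes differ by at most one. Each fragment has mass at most $H$.

An \emph{operation} is a triple $(x,Q,Q')$, where $Q'$ is a fragment of $Q$. It opens the owner of $x$, if that copy is alive, and closes $Q'$. Its \emph{imbalance} is the change it causes in
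\[
Y=\#\{\text{open copies}\}+\delta\cdot\#\{\text{alive copies}\}.
\]
Its \emph{nominal rate} is $\delta\Pr[Q_x=Q]$. The process performs it at $1+\xi$ times this rate if its imbalance is negative, and at the nominal rate otherwise. The process stops when no copy is alive. We repeat it until at most $Y_0+\lambda^{-1}\ln(1/\varepsilon)$ copies are open.

\paragraph{Running time.}
Let $n$ be the number of copies, and run a Poisson clock of rate $2n^2$. At each ring, pick one of $n/\delta$ token slots and one of $n$ fragment indices uniformly. If the token exists, sample $Q_x$. If the fragment exists too, perform the operation with probability $(1+\xi)/2$ or $1/2$, according to its imbalance. This simulates the process, and it only requires the number of rings within each step of $\widehat P$. Every alive copy is opened or closed at nominal rate at least $1$, so the expected duration is $O(\log(n+1))$.

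\subsection{Analysis of the Number of Open Facilities}

The argument is that of~\cite[Section~6]{BGH26b}, averaged over the sets $Q_x$.

\begin{lemma}\label{lem:count}
A run is rejected with probability at most $\varepsilon$.
\end{lemma}

\begin{proof}
Fix the state. Let $I^+$ and $I^-$ be the sums of the positive and negative parts of the imbalances, weighted by nominal rates. Suppose first that no set is cut. Each alive copy then adds $1-\delta$ to $Y$ at rate $\delta$, and subtracts $\delta$ at rate $1-\delta$. So $I^+=I^-$.

A set $Q$ is cut only if $y(Q)>H$. Its imbalance before cutting is $-z$, where $z\ge y(Q)-1\ge H-1$. All its fragments have negative imbalance, and their total exceeds $-z$ by at most $y(Q)/H\le z/(H-1)$. After cutting, we therefore have $I^-\ge(1-\frac1{H-1})I^+$, and so $(1+\xi)I^-\ge(1+\xi/2)I^+$.

All imbalances lie in $[-H,1]$. Hence the drift of $e^{\lambda Y}$ under the actual rates is at most
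\[
\lambda e^{\lambda Y}\bigl(e^{\lambda}I^+-(1+\xi)e^{-\lambda H}I^-\bigr)\le0 .
\]
Thus $\E[e^{\lambda|O|}]\le e^{\lambda Y_0}$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Analysis of the Connection Cost}

Fix a client $j$. Let $U$ be the set of alive copies in $F_j$. The analysis maintains a set $S\subseteq U$ and a number $b$. Initially $S=F_j$ and $b$ is the diameter of the metric. Write $y=y(S)$, $V=V(S)$, and $a=a_v(y)$, and define
\[
\Phi_0=aV+(1-y)b,\qquad
\Phi=\Phi_0-\frac{v^2\Disp(S)}{40000}+3\delta V(U).
\]
Since $a\ge1$ and $\Disp(S)\le2V$, we have $\Phi\ge0$.

An operation is \emph{relevant} if it shrinks $U$. Other operations leave $S$ and $b$ unchanged. A relevant operation $(x,Q,Q')$ with owner $h$ replaces $b$ by $\min\{b,d_h\}$ and removes $Q'\cup\{h\}$ from $S$. If $h\in S$ and $Q'$ is the first fragment of $Q$, we call the operation a \emph{hit}. A hit also removes from $S$ every copy $i$ with $ad_i\ge d_h$.

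The \emph{nominal drift} of a function is its time derivative plus the sum of its jumps weighted by nominal rates.

\begin{lemma}\label{lem:drift}
The nominal drift of $\Phi$ is nonpositive.
\end{lemma}

\begin{proof}
If $S=\varnothing$, then $\Phi$ cannot increase. Assume $S\ne\varnothing$, and identify each copy in $S$ with its token. Steps 1--3 follow the one-opening analysis of~\cite{HMM26}, adapted to random sets and fragments.

\emph{Step 1: tokens $x\notin S$.}
Let $b_x=\min\{b,d(j,x)\}$. If a fragment removes copies of mass $y'$ and cost $V'$ from $S$, then $\Phi_0$ changes by at most
\begin{equation}\label{eq:remove}
y'(b_x-2PV)-aV'+2Py'V' .
\end{equation}
This expression is superadditive over disjoint sets. So its sum over the fragments of $Q_x$ is at most its value for all of $Q_x\cap S$. For that set, independence and $2qq'\le q^2+q'^2$ give
\[
2\,\E[y'V']\le\delta\sum_{i\in S}q_{xi}^2(V+yd_i)+2\delta^2\sum_{i\in S}q_{xi}d_i .
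\]
For $i\in S$, let $\rho_i$ be the average of $q_{ti}$ over $t\in S$, so that $\delta\sum_{x\notin S}q_{xi}=1-y\rho_i$. Choose $s_i\in[0,1]$ with $\delta\sum_{x\notin S}q_{xi}^2=s_i(1-y\rho_i)$. The tokens outside $S$ then contribute at most
\begin{equation}\label{eq:outside}
\delta\sum_{i\in S}\Bigl[\delta\sum_{x\notin S}q_{xi}b_x+(1-y\rho_i)\bigl(Ps_i(V+yd_i)-ad_i-2PV\bigr)\Bigr]+\delta V .
\end{equation}
Whenever $q_{xi}>0$, we have both $b_x\le b$ and, by~\eqref{eq:taper}, $b_x\le d_i+(1-Pq_{xi}+\delta)r_i$. Split the weight $1-y\rho_i$ as $(1-y)+y(1-\rho_i)$. Using the first bound on the first part and the second bound on the rest gives
\begin{equation}\label{eq:backup}
\delta\sum_{x\notin S}q_{xi}b_x\le(1-y)b+y(1-\rho_i)\bigl(d_i+(1-Ps_i+\delta)r_i\bigr).
\end{equation}

\emph{Step 2: tokens $h\in S$.}
After the hit with first fragment $Q_1$, the value of $\Phi_0$ is at most
\[
d_h-\delta\sum_{i\in S\setminus Q_1}(d_h-ad_i)_+ .
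\]
For a later fragment $Q'$, we split the update in two. First we lower $b$ and remove $Q'$. By~\eqref{eq:remove} and $V'\le V$, this adds at most $\delta\sum_{i\in Q'\cap S}(d_h-ad_i)_+$ to $\Phi_0$. Then we remove $h$ from the remaining set $S'$. Put $z=\delta\bigl(y(S')d_h+V(S'\setminus\{h\})\bigr)$. This removal lowers $\Phi_0$ by at least $2Pz$ and lowers the dispersion by at most $2z$. It does not increase $\Phi$, so we ignore it from now on.

Summing over the fragments and averaging over $Q_h$, the tokens in $S$ contribute at most
\begin{equation}\label{eq:inside}
V-y\Phi_0-\delta^2\sum_{h,i\in S}(1-q_{hi})(d_h-ad_i)_+ .
\end{equation}

\emph{Step 3: collecting the terms.}
The terms containing $b$ in~\eqref{eq:outside}--\eqref{eq:inside} cancel. If $V=0$, then~\eqref{eq:taper} gives $(1-\rho_i)r_i=0$. All remaining terms then vanish and $\Disp(S)=0$, so we are done.

Otherwise put $D_i=yd_i/V$ and $R_i=yr_i/V$ for $i\in S$. These data are admissible, by~\eqref{eq:taper}, $\widehat P\le P$, and $d(i,t)\le d_i+d_t$. Admissibility gives $X_i\le Z_i$, so the term $\delta r_i$ in~\eqref{eq:backup} contributes at most $2\delta V$ in total. As $a\le\bar a$, the sum of~\eqref{eq:outside} and~\eqref{eq:inside} is at most
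\begin{align*}
&V\bigl(1-(1+y)a-2Py\bigr)+3\delta V\\
&\qquad+yV\,\E_i\Bigl[(1-\rho_i)D_i+(1-Ps_i)X_i+(1-y\rho_i)Ps_iZ_i+\rho_i(aD_i+2Py)-I_i\Bigr].
\end{align*}
Since $a-1=\mu+2Py$, the bracket equals $\Lambda_i+D_i+Z_i$, whose mean is $\E_i\Lambda_i+3$. Add the time derivative and apply Lemma~\ref{lem:scalar}(d), followed by Theorem~\ref{thm:comparison}. The drift of $\Phi_0$ is at most
\[
V\bigl(y\,\E_i\Lambda_i-2P(y-v)^2\bigr)+3\delta V
\le-\frac{v^2m\,yV}{2000}+3\delta V
\le-\frac{v^2\Disp(S)}{8000}+3\delta V .
\]
The last step uses $\Disp(S)=yV\,\E_{i,t}|D_i-D_t|\le4m\,yV$.

\emph{Step 4: the other two terms of $\Phi$.}
Hits occur at rate $y\le1$, and each copy is closed at rate at most $1$. So a given pair of copies in $S$ loses its contribution to $\Disp(S)$ at rate at most $3$. Also $\partial_\tau v^2=-2v^2$. The drift of $-v^2\Disp(S)/40000$ is therefore at most $v^2\Disp(S)/8000$. Each copy leaves $U$ at rate at least $1$, so the drift of $3\delta V(U)$ is at most $-3\delta V$. The three bounds sum to zero.
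\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Consider $(1+\xi)^{|U|}\Phi$, as in~\cite{BGH26b}. A relevant operation lowers $|U|$ by at least one, and its actual rate is between $1$ and $1+\xi$ times its nominal rate. Suppose it changes $\Phi$ to $\Phi'$. Since $\Phi,\Phi'\ge0$, its contribution to the actual drift is at most its nominal rate times $(1+\xi)^{|U|}(\Phi'-\Phi)$. By Lemma~\ref{lem:drift}, $(1+\xi)^{|U|}\Phi$ is a bounded supermartingale.

At termination, $U=S=\varnothing$ and $\Phi=b\ge d(j,O)$. Initially, $|U|=1/\delta$ and $\Phi\le(\beta+3\delta)V_j-M_j/20000$. By Lemma~\ref{lem:count}, conditioning on acceptance costs a factor of at most $1/(1-\varepsilon)$. Finally, $(1+\xi)^{1/\delta}/(1-\varepsilon)\le e^\varepsilon/(1-\varepsilon)\le1+3\varepsilon$.
\end{proof}

\section{An Algorithm That Opens Clients}\label{sec:B}

\begin{theorem}\label{thm:B}
If $C\subseteq F$, there is a randomized polynomial-time algorithm that opens at most $\lceil Y_0\rceil$ facilities and satisfies $\E[d(j,O)]\le1.73\,(V_j+1000M_j)$ for every client $j$.
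\end{theorem}

\subsection{Radii and Isolated Clients}

Let $\eta=1/1000$. The \emph{radius} of a client $j$ is $R_j=V_j+M_j/\eta$, and its \emph{head} is $H_j=\{i\in F_j:d(i,j)\le R_j\}$.

\begin{lemma}\label{lem:head}
We have $V(F_j\setminus H_j)\le\eta R_j$ and $y(H_j)\ge1-\eta$.
\end{lemma}

\begin{proof}
If $M_j=0$, then $H_j=F_j$. Otherwise, every $d_i>R_j$ satisfies $d_i\le(d_i-V_j)R_j/(R_j-V_j)$. Summing gives the first bound, and the second follows from it.
\end{proof}

Call $j$ \emph{isolated} if the copies within distance $\frac52R_j$ of $j$ have mass at most $\frac43$. The \emph{score} of $j$ is $\frac{24}{25}R_j$ if $j$ is isolated, and $R_j$ otherwise.

\subsection{Algorithm}

The bundles and the matching are those of Charikar and Li~\cite{CL12}, in the form used in~\cite{BGH26b}. The scores and the final step are what differ.

\paragraph{Filtering.}
Scan the clients by nondecreasing score. If an earlier representative $r$ satisfies $d(j,r)\le2\max\{R_j,R_r\}$, set $r(j)=r$. Otherwise $j$ becomes a representative, and $r(j)=j$.

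\paragraph{Bundles.}
For a representative $r$, let $B_r$ be half the distance to the nearest other representative, or $\infty$ if there is none. Its \emph{bundle} is $U_r=\{i\in F_r:d(i,r)<B_r\}$. The bundles are disjoint. Since $B_r>R_r$, we have $H_r\subseteq U_r$, and so $1-\eta\le y(U_r)\le1$. Repeatedly match the two closest unmatched representatives, until at most one is left.

\paragraph{Rounding.}
The items are the bundles and the single copies outside all bundles, each valued at its mass. Apply Lemma~\ref{lem:dep} with the matched pairs of bundles, and open every selected single copy. Independently for each selected bundle $U_r$, draw a uniform copy $i\in U_r$. If $r$ is isolated and $i\in H_r$, open \emph{the client $r$} with probability $1/8$. In all other cases open $i$. At most $\lceil Y_0\rceil$ facilities are opened.

\begin{lemma}\label{lem:rep}
Every representative $r$ satisfies $\E[(d(r,O)-R_r)_+]\le5\eta R_r$.
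\end{lemma}

\begin{proof}
If $r$ is the only representative, then $U_r=F_r$ is always selected. Otherwise let $s$ be a nearest other representative. The first of $r,s$ to be matched lies in a pair at distance at most $2B_r$. Both representatives of this pair are within $4B_r$ of $r$, and both have bundle radius at most $B_r$. One of the two bundles is selected, so $d(r,O)\le5B_r$ always.

The bundle $U_r$ is unselected with probability $y(F_r\setminus U_r)$, and the copies in $F_r\setminus U_r$ are at distance at least $B_r$ from $r$. In either case, therefore,
\[
\E[(d(r,O)-R_r)_+]\le\delta\sum_{i\in U_r\setminus H_r}d(i,r)+5\delta\sum_{i\in F_r\setminus U_r}d(i,r)\le5\eta R_r,
\]
by Lemma~\ref{lem:head}.
\end{proof}

\begin{lemma}\label{lem:product}
Fix a set of locations, and let $\pi_K$ be the probability that item $K$ opens a facility in this set. The probability that no facility in the set opens is at most $\prod_K(1-\pi_K)$.
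\end{lemma}

\begin{proof}
Let $z_K$ be the value of $K$, and write $\pi_K=\alpha_Kz_K$. The probability in question is
\[
\E\prod_K\bigl((1-\alpha_K)+\alpha_K(1-X_K)\bigr).
\]
Expand the product and apply Lemma~\ref{lem:dep} to each term.
\end{proof}

\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix $j$ and let $r=r(j)$. If $R_j=0$, then $R_r=d(j,r)=0$, and Lemma~\ref{lem:rep} gives $d(j,O)=0$. Otherwise rescale so that $R_j=1$. We must show that $\E[d(j,O)]\le1.73$.

The score of $r$ is at most that of $j$. Hence $R_r\le\frac{25}{24}$, and $d(j,r)+R_r\le L$, where
\[
L=\begin{cases}
3&\text{if $j$ and $r$ are isolated (and then $d(j,r)\le2$)},\\
3-\frac1{25}&\text{if $j$ is isolated and $r$ is not},\\
\frac{25}8&\text{if $j$ is not isolated}.
\end{cases}
\]
Let $\psi(t)=\Pr[d(j,O)>t]$. By Lemma~\ref{lem:rep},
\begin{equation}\label{eq:int}
\E[d(j,O)]\le1+\int_1^L\psi(t)\,dt+0.0053 .
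\end{equation}

We bound $\psi$ with Lemma~\ref{lem:product}. A copy in the head of an isolated representative opens with probability $\frac78\delta$, and any other copy opens with probability $\delta$. The bundle of an isolated representative $c$ opens $c$ itself with probability $y(H_c)/8$. Within one item these events are disjoint, and we separate their contributions using $1-\pi-\pi'\le(1-\pi)e^{-\pi'}$.

For an isolated representative $c$, put $a_c=y(H_c\cap H_j)$. Let $\mathcal K$ be the set of isolated representatives within distance $\frac73$ of $j$.

\emph{Case I: some isolated representative $c\notin\mathcal K$ has $a_c>0$.}
Then $R_c\ge d(j,c)-1>\frac43$. All of $H_j$ lies within distance $R_c+2\le\frac52R_c$ of $c$. Since $c$ is isolated, $y(H_c\cup H_j)\le\frac43$, and so $a_c\ge\frac23-2\eta$. For $t\ge1$,
\[
\psi(t)\le\bigl(1-\tfrac78a_c\bigr)\exp\bigl(-\tfrac78(1-\eta-a_c)\bigr)\le0.313,
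\]
because the middle expression decreases in $a_c$. Now~\eqref{eq:int} is at most $1+\frac{17}8\cdot0.313+0.0053<1.68$.

\emph{Case II: every isolated representative with $a_c>0$ lies in $\mathcal K$.}
Let $n=|\mathcal K|$. For $a\in[0,1]$, the function $(1-\frac78a)e^a$ is at most $e^{a/8}$. It is also at most $\frac78e^{1/7}<1.0094$. Thus, for $t\ge1$,
\[
\psi(t)\le e^{-y(H_j)}\prod_{c\in\mathcal K}\bigl(1-\tfrac78a_c\bigr)e^{a_c}\le e^{-0.999}\min\{1.0094^n,\ e^{1/8}\}.
\]
For $t\ge\frac73$, opening any $c\in\mathcal K$ also serves $j$. The factor of $c$ becomes
\[
\bigl(1-\tfrac78a_c-\tfrac18y(H_c)\bigr)e^{a_c}\le\bigl(\tfrac78(1-a_c)+\tfrac\eta8\bigr)e^{a_c}\le0.876,
\]
so $\psi(t)\le e^{-0.999}\,0.876^n$. If $j$ is not isolated, there is mass at least $\frac13$ outside $H_j$ within distance $\frac52$ of $j$. For $t\ge\frac52$, this multiplies the last bound by $e^{-7/24}$. Consequently,
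\[
\int_1^L\psi(t)\,dt\le e^{-0.999}\Bigl[\tfrac43\min\{1.0094^n,\ e^{1/8}\}+z\cdot0.876^n\Bigr],
\]
where, in the three cases defining $L$, respectively,
\[
z=\tfrac23,\qquad z=\tfrac23-\tfrac1{25},\qquad z=\tfrac16+\tfrac58e^{-7/24}<0.6336 .
\]

In the first case $r\in\mathcal K$, so $n\ge1$. Hence for $n=0$ the bracket is below $\frac43+0.6336<1.967$. For $n\ge1$ we use $z\le\frac23$. The bracket is then below $1.93$ for $n=1$, below $1.88$ for $n=2$, and at most $\frac43e^{1/8}+\frac23\cdot0.876^3<1.96$ for $n\ge3$. By~\eqref{eq:int},
\[
\E[d(j,O)]\le1+1.967\,e^{-0.999}+0.0053<1.73.\qedhere
\]
\end{proof}

\section{Combining the Roundings: An Approximation Below \texorpdfstring{$1+2/e$}{1+2/e}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Apply Theorem~\ref{thm:pre} with a small constant $\varepsilon$. Let $\sigma=1/(1+3.46\cdot10^7)$, so that $1730\,\sigma=(1-\sigma)/20000$. With probability $\sigma$ run the algorithm of Theorem~\ref{thm:B}, and otherwise run that of Theorem~\ref{thm:A}. Either one opens at most $k+O_\varepsilon(1)$ facilities.

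Condition on the preprocessed solution. The terms in $M_j$ cancel, and
\[
\E[d(j,O)]\le(1+3\varepsilon)\bigl(\beta+3\delta-\sigma(\beta-1.73)\bigr)V_j .
\]
Here $\sigma(\beta-1.73)>1.66\cdot10^{-10}$. Averaging over the preprocessing costs a further factor $1+O(\varepsilon)$. A sufficiently small absolute constant $\varepsilon$ gives the claim.
\end{proof}

The next argument is the known way of removing extra facilities through stable instances; compare~\cite{LS16}. It never changes the candidate set.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c\ge1$ be an integer constant for which Theorem~\ref{thm:rounding} holds. If $k\le c$, use exhaustive search. Otherwise put $\varepsilon=10^{-11}$ and $\alpha=\varepsilon/c$, and compute the following candidates.
\begin{itemize}
\item Round an optimal LP solution for budget $k-c$ using Theorem~\ref{thm:rounding}.
\item For every $k'\in\{k-c+1,\dots,k\}$, run the algorithm of Theorem~\ref{thm:abs} with budget $k'$, parameter $\alpha$, and ratio $3/2$. Stop it if it exceeds its time bound.
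\end{itemize}
Return the cheapest feasible candidate.

Suppose some $k'$ in this range has $\OPT_{k'-1}>(1+\alpha)\OPT_{k'}$, and take the largest one. Then $\OPT_{k'}\le(1+\alpha)^c\OPT_k\le e^\varepsilon\OPT_k$, so its candidate costs at most $1.5e^\varepsilon\OPT_k$. If there is no such $k'$, then $\OPT_{k-c}\le e^\varepsilon\OPT_k$. The first candidate has at most $k$ facilities, and its expected cost is at most
\[
(\beta-1.5\cdot10^{-10})\,e^\varepsilon\,\OPT_k\le(\beta-10^{-10})\OPT_k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ufl}]
We use greedy augmentation~\cite{CG05,MYZ06}, in the form stated in~\cite[Section~2]{HMM26}. Let an optimal solution have opening cost $F^*$ and connection cost $C^*$, and let $s\ge1$. If a solution with costs $F_0,C_0$ satisfies $sF_0+C_0\le sF^*+\beta'C^*$, then greedy augmentation turns it into a solution of total cost at most
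\[
(1+\ln s)F^*+\Bigl(1+\frac{\beta'-1}s\Bigr)C^* .
\]

For every $k$, run the algorithm of Theorem~\ref{thm:main} repeatedly, keep the best output, and augment it. Return the cheapest result. Let $\beta'=\beta-5\cdot10^{-11}$, and consider the value of $k$ used by the optimum. By Markov's inequality, with high probability we obtain $F_0\le F^*$ and $C_0\le\beta'C^*$. Take $\ln s=\alpha_*-1-10^{-11}$. Since $(\beta-1)e^{1-\alpha_*}=\alpha_*-1$, both coefficients above are at most $\alpha_*-10^{-11}$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AL24} A.~Anand and E.~Lee. Separating $k$-median from the supplier version. IPCO 2024.

\bibitem{AGK04} V.~Arya, N.~Garg, R.~Khandekar, A.~Meyerson, K.~Munagala, and V.~Pandit. Local search heuristics for $k$-median and facility location problems. \emph{SIAM J. Comput.}, 2004.

\bibitem{ABS10} P.~Awasthi, A.~Blum, and O.~Sheffet. Stability yields a PTAS for $k$-median and $k$-means clustering. FOCS 2010.

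\bibitem{BCF26} R.-D.~Buhai, V.~Cohen-Addad, H.~Fleischmann, A.~Gupta, A.~Jub\'es Monforte, M.~R.~Pittu, M.~Stouras, O.~Svensson, and L.~Vogl. A better-than-2 approximation for $k$-median, Parts I and II. arXiv:2610.18144 and arXiv:2610.17172, 2026.

\bibitem{BGH26a} J.~Byrka, Y.~Guo, Y.~Hu, S.~Li, C.~Wan, and Z.~Wang. $k$-Clustering via iterative randomized rounding. arXiv:2604.06046, 2026.

\bibitem{BGH26b} J.~Byrka, Y.~Guo, Y.~S.~Hu, S.~Li, Y.~Shin, P.~Vajanopath, C.~Wan, and Z.~Wang. Iterative randomized rounding for $k$-median in general and Euclidean metrics. arXiv:2610.31229, 2026.

\bibitem{CG05} M.~Charikar and S.~Guha. Improved combinatorial algorithms for facility location problems. \emph{SIAM J. Comput.}, 2005.

\bibitem{CGTS02} M.~Charikar, S.~Guha, \'E.~Tardos, and D.~B.~Shmoys. A constant-factor approximation algorithm for the $k$-median problem. \emph{J. Comput. Syst. Sci.}, 2002.

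\bibitem{CL12} M.~Charikar and S.~Li. A dependent LP-rounding approach for the $k$-median problem. ICALP 2012.

\bibitem{CGLSS25} V.~Cohen-Addad, F.~Grandoni, E.~Lee, C.~Schwiegelshohn, and O.~Svensson. A $(2+\varepsilon)$-approximation algorithm for metric $k$-median. STOC 2025.

\bibitem{GK99} S.~Guha and S.~Khuller. Greedy strikes back: Improved facility location algorithms. \emph{J. Algorithms}, 1999.

\bibitem{HMM26} M.~Hajiaghayi, M.~Mahdian, and V.~Mirrokni. Metric facility location at the approximation threshold. arXiv:2611.35229, 2026.

\bibitem{HLPST19} D.~G.~Harris, S.~Li, T.~Pensyl, A.~Srinivasan, and K.~Trinh. Approximation algorithms for stochastic clustering. \emph{J. Mach. Learn. Res.}, 2019.

\bibitem{JMS02} K.~Jain, M.~Mahdian, and A.~Saberi. A new greedy approach for facility location problems. STOC 2002.

\bibitem{JV01} K.~Jain and V.~V.~Vazirani. Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation. \emph{J. ACM}, 2001.

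\bibitem{LS16} S.~Li and O.~Svensson. Approximating $k$-median via pseudo-approximation. \emph{SIAM J. Comput.}, 2016.

\bibitem{MYZ06} M.~Mahdian, Y.~Ye, and J.~Zhang. Approximation algorithms for metric facility location problems. \emph{SIAM J. Comput.}, 2006.

\bibitem{OAI26} OpenAI. The approximation threshold for metric $k$-median. Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem{Sri01} A.~Srinivasan. Distributions on level-sets with applications to approximation algorithms. FOCS 2001.

\end{thebibliography}

\end{document}
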